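# Global well-posedness of the defocusing cubic NLS in $H^{1/2}$ on every closed surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation on an arbitrary closed Riemannian surface is globally well-posed in $H^s$ for every $s\ge 1/2$, with unconditional uniqueness. The previous range, due to Hani, was $s>2/3$. The proof uses an almost conserved quantity built from time translates of the solution, together with a trilinear estimate on semiclassical time intervals.

## 1. Introduction

Let $M$ be a smooth compact Riemannian surface without boundary. We study
$$i\partial_tu+\Delta u=|u|^2u,\qquad u(0)=u_0\in H^s(M).\tag{1.1}$$

### Previous results

Burq, Gérard and Tzvetkov [2] proved local well-posedness for $s>1/2$ and global well-posedness for $s\ge1$. Hani [9] proved global well-posedness for $2/3<s<1$, with the bound
$$\|u(t)\|_{H^s}\lesssim (1+|t|)^{\frac{4s(1-s)}{6s-4}+\varepsilon}.\tag{1.2}$$
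To my knowledge these are still the best results on a general surface; see the accounts in [1, 4].

More is known in special geometries. On the square torus, Herr and Kwak [10] proved global well-posedness for all $s>0$. On the sphere and on Zoll surfaces the local theory reaches $s>1/4$ [3], but the best global result I know of is again Hani's.

### The new result

Solutions are understood in the sense of distributions. Since $H^{1/2}\subset L^4$, the equation makes sense for $u\in L^\infty(J;H^{1/2})$, where $J$ is an interval. Such a solution belongs to $C(J;L^2)$.

**Theorem 1.** *Let $M$ be any closed surface and let $1/2\le s<1$.*

1. *For every $u_0\in H^s(M)$, equation (1.1) has a solution $u\in C(\mathbb R;H^s)$. For every $T$, the map $u_0\mapsto u$ is continuous from $H^s$ to $C([-T,T];H^s)$.*
2. *Any two solutions $u,v\in L^\infty(J;H^{1/2})$ of norm at most $R$ satisfy*
$$\|u(t)-v(t)\|_{L^2}\le Ce^{C|t-t_0|}\|u(t_0)-v(t_0)\|_{L^2}\qquad(t,t_0\in J),$$
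*with $C=C(M,R)$. In particular, uniqueness is unconditional.*
3. *If $s>1/2$, then for every $\varepsilon>0$,*
$$\|u(t)\|_{H^s}\le C(M,s,\varepsilon,\|u_0\|_{H^s})\,(1+|t|)^{\frac{4s(1-s)}{6s-3}+\varepsilon}.$$

Thus every local solution constructed in [2] for (1.1) is global. At $s=1/2$, even local well-posedness appears to be new on a general surface. The global result also improves the known range on the round sphere, and part 3 improves (1.2) for every $s\in(2/3,1)$. We do not claim that $1/2$ is optimal, or that the flow is uniformly continuous in $H^{1/2}$.

### Method

We follow the almost-conservation strategy of Colliander, Keel, Staffilani, Takaoka and Tao [5], with a different functional. Put $v(t)=u(t+h)$ and $w=v-u$, and define
$$G_h(t)=\tfrac12\|w(t)\|_{L^2}^2-\operatorname{Im}\int_M v(t)\overline{u(t)}-\tfrac12\int_t^{t+h}\|u(r)\|_{L^4}^4\,dr.\tag{1.3}$$
Averaged over $0<h<N^{-2}$, this controls $N^{-2}$ times the kinetic energy below frequency $N$, plus the mass above frequency $N$. Its derivative consists of terms $\int fg\,\bar w^2$ with $f,g\in\{u,v\}$. No multilinear spectral multipliers occur, and the same expression governs uniqueness.

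We estimate these terms using Hani's bilinear estimate [8] and a new trilinear estimate, Proposition 2. The latter is a variable-coefficient substitute for the angularly refined Euclidean estimate of [6].

Several other ideas are borrowed. Time derivatives were used to build modified energies above $H^1$ in [12]. Frequency-dependent time intervals appear in [2, 11], and frequency envelopes in [14]. Lemma 4 is a classical interaction-functional argument; compare [7, 13].

## 2. Notation and quoted results

Frequencies $A,B,K,L,N$ range over $\{1,2,4,\dots\}$. Let $P_1=\mathbf 1_{[0,2)}(\sqrt{-\Delta})$, and $P_K=\mathbf 1_{[K,2K)}(\sqrt{-\Delta})$ for $K\ge2$. We write $f_K=P_Kf$, and define $f_{\le K}$ and $f_{>K}$ accordingly. Set
$$D=i\partial_t+\Delta,\qquad F(u)=|u|^2u,\qquad \langle f,g\rangle=\int f\bar g,$$
$$A\wedge B=\min(A,B),\qquad \beta(A,B)=\Big(\frac{\min(A,B)}{\max(A,B)}\Big)^{1/2}.$$
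The norm $\|\cdot\|_p$ is spatial. An unadorned $\|\cdot\|$ is the space-time $L^2$ norm.

We use the Gagliardo–Nirenberg inequality $\|f\|_p\lesssim\|f\|_2^{2/p}\|f\|_{H^1}^{1-2/p}$ for $2\le p<\infty$. We also use Bernstein's inequalities: for $2\le p\le\infty$,
$$\|\nabla^jf_{\le K}\|_p\lesssim K^{j+1-2/p}\|f\|_2,\qquad \|f_{\le K}\|_2\lesssim K^{1-2/p}\|f\|_{p'}.$$
For $A\le B\le K$, estimating the product in $L^2$ and in $H^2$ gives
$$\|P_L(f_Ag_Bh_K)\|_2\lesssim AB\min(1,K^2/L^2)\|f_A\|_2\|g_B\|_2\|h_K\|_2.\tag{2.1}$$
Hence the norm $\|f\|_{\mathcal B}=\sum_LL\|f_L\|_2$, which controls $\|f\|_\infty$, satisfies
$$\|fgh\|_{\mathcal B}\lesssim\|f\|_{\mathcal B}\|g\|_{\mathcal B}\|h\|_{\mathcal B}.\tag{2.2}$$

Besides the Euclidean $L^4$ Strichartz estimate and standard pseudodifferential calculus, we quote three results.

**(Q1)** [2] Smooth data give global smooth solutions of (1.1), which conserve mass and energy.

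**(Q2)** Let $\psi$ be a smooth cutoff in a coordinate chart. There is $p\in C_c^\infty(\mathbb R^2\setminus\{0\})$ such that, for all $n$,
$$\|(1-p(-i\nabla/K))(\psi f_K)\|_{H^2(\mathbb R^2)}\lesssim_n K^{-n}\|f\|_2.$$
This follows from the semiclassical functional calculus; see [2, Proposition 2.1 and its proof] or [15, Chapter 14].

**(Q3)** ([8]; also stated in [9, §3].) Let $\mathcal P,\mathcal P'$ be differential operators of orders $a,b\ge0$. If $A\le B$ and $|I|\lesssim 1/B$, then
$$\|\mathcal Pe^{it\Delta}f_A\cdot\mathcal P'e^{it\Delta}g_B\|_{L^2(I\times M)}\lesssim A^aB^b(A/B)^{1/2}\|f\|_2\|g\|_2.$$
In particular, $\|e^{it\Delta}f_B\|_{L^4(I\times M)}\lesssim\|f\|_2$.

## 3. A trilinear estimate

**Proposition 2.** *Let $K^{3/4}\le B\le K$ and $\Lambda_0\ge K^{3/2}$. Let $u_1=e^{it\Delta}f_K$ and $u_2=e^{it\Delta}g_B$, with $\|f\|_2,\|g\|_2\le1$. For every smooth $w$ supported in $|t|\le1/K$,*
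$$\Big|\iint u_1u_2\bar w\Big|\lesssim\Big(\frac{\Lambda_0}{KB}\Big)^{1/2}\Big(\|w\|+K^{-2}\|w\|_{L^2_tH^2_x}+\Lambda_0^{-1}\|Dw\|\Big).$$

We will freeze the metric on balls of radius $K^{-1/2}$. The first lemma is the estimate on one ball. The second lets us sum over the balls without loss.

Let $\Delta_0$ be the Euclidean Laplacian. For a constant $\kappa\sim1$, define on $\mathbb R\times\mathbb R^2$
$$D_\kappa=i\partial_t+\kappa\Delta_0,\qquad Q_\Lambda=\mathbf 1_{[-\Lambda,\Lambda]}(D_\kappa),\qquad [g]_\lambda=\lambda^{1/2}\sum_{k=0}^3\lambda^{-k}\|D_\kappa^kg\|.$$

**Lemma 3** (compare [6]). *Let $g_1,g_2$ have spatial Fourier supports in $\Sigma_1\subset\{|\xi|\sim K\}$ and $\Sigma_2\subset\{|\zeta|\sim B\}$, where $B\le K$. If $0<\lambda_2\le\lambda_1\le\Lambda$, then*
$$\|Q_\Lambda(g_1g_2)\|\lesssim\Big(\frac{\Lambda}{KB}\Big)^{1/2}[g_1]_{\lambda_1}[g_2]_{\lambda_2}.\tag{3.1}$$
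*If moreover $\kappa|\xi\cdot\zeta|\ge\epsilon_0KB\ge\Lambda$ on $\Sigma_1\times\Sigma_2$, then*
$$\|Q_\Lambda(g_1g_2)\|\lesssim_{\epsilon_0}\Big(\frac{\lambda_1}{KB}\Big)^{5/2}[g_1]_{\lambda_1}[g_2]_{\lambda_2}.\tag{3.2}$$

*Proof.* Fourier inversion in time gives $g_j=\int e^{it\sigma}e^{i\kappa t\Delta_0}g_j^\sigma\,d\sigma$. By Plancherel and Cauchy–Schwarz,
$$\int\Big(1+\frac{|\sigma|}{\lambda_j}\Big)^{1/2}\|g_j^\sigma\|_2\,d\sigma\lesssim[g_j]_{\lambda_j},\qquad\int_{|\sigma|\ge R}\|g_j^\sigma\|_2\,d\sigma\lesssim\Big(\frac{\lambda_j}R\Big)^{5/2}[g_j]_{\lambda_j}.\tag{3.3}$$
For fixed $\sigma_1,\sigma_2$, the operator $Q_\Lambda$ restricts the interacting frequencies to
$$|\sigma_1+\sigma_2+2\kappa\,\xi\cdot\zeta|\le\Lambda.$$
Under the hypothesis of (3.2), this forces $|\sigma_1+\sigma_2|\ge\epsilon_0KB$. So (3.2) follows from (3.3) and the $L^4$ Strichartz estimate.

In general, the restriction forces $|\xi\cdot\zeta|\le\theta|\xi||\zeta|$, where $\theta\sim(\Lambda+|\sigma_1|+|\sigma_2|)/(KB)$. By (3.3), it suffices to bound the restricted product of two normalized free waves by $C\theta^{1/2}$ in $L^2$. For $\theta\gtrsim1$, this again follows from the Strichartz estimate.

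For small $\theta$, let $a,b$ be the moduli of the Fourier transforms of the data. For $\nu\in S^1$, put $b_\nu=b\,\mathbf 1_{\{|\nu\cdot\zeta|\le\theta|\zeta|\}}$. By duality we must estimate
$$\int_{S^1}\iint a(r\nu)\,b_\nu(\zeta)\,\Phi(r\nu+\zeta,\,r^2+|\zeta|^2)\,r\,dr\,d\zeta\,d\nu,\qquad\|\Phi\|_{L^2(\mathbb R^3)}=1.$$
For fixed $\nu$, the map $(r,\zeta)\mapsto(r\nu+\zeta,r^2+|\zeta|^2)$ is at most two-to-one. Its Jacobian is $2|r-\nu\cdot\zeta|\sim r$ on the support. By Cauchy–Schwarz, the integral is at most a constant times
$$\int_{S^1}\Big(\int a(r\nu)^2r\,dr\Big)^{1/2}\|b_\nu\|_2\,d\nu\lesssim\theta^{1/2}\|a\|_2\|b\|_2.$$
The last step uses $\int\|b_\nu\|_2^2\,d\nu\lesssim\theta\|b\|_2^2$. ∎

**Lemma 4.** *Let $U,V$ be smooth vector fields on $\mathbb R^2$, integrable together with all their derivatives. Suppose their first components $U^1,V^1$ are nonnegative. Then*
$$\Big|\int\det(U,V)\Big|\le2\|\operatorname{div}U\|_1\|\operatorname{div}V\|_1.$$

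*Proof.* We have $0\le\int U^1(x,r)\,dr\le\|\operatorname{div}U\|_1$, and this integral tends to zero as $|x|\to\infty$. The same holds for $V$. Put
$$E(x)=\iint_{r<r'}U^1(x,r)V^1(x,r')\,dr\,dr'.$$
Substitute $\partial_1U^1=\operatorname{div}U-\partial_2U^2$, and likewise for $V$. This gives
$$\Big|E'(x)-\int\det(U,V)(x,r)\,dr\Big|\le\|\operatorname{div}U(x,\cdot)\|_{L^1(\mathbb R)}\|\operatorname{div}V\|_1+\|\operatorname{div}V(x,\cdot)\|_{L^1(\mathbb R)}\|\operatorname{div}U\|_1.$$
Integrate in $x$. ∎

*Proof of Proposition 2.* Normalize the sum of the three norms of $w$ to be $1$. For bounded $K$, Hölder's inequality suffices, so assume $K$ is large. Put
$$K_1=K,\qquad K_2=B,\qquad\ell=K^{-1/2},\qquad\lambda_j=K_j/\ell.$$

**Step 1: coordinates.** Take a finite partition of unity $\sum\psi^3=1$ subordinate to isothermal charts, and fix one $\psi$. In its chart, $\Delta=\kappa(x)\Delta_0$ and the volume element is $\kappa^{-1}dx$. Extend $\kappa$ from a neighbourhood of $\operatorname{supp}\psi$ to a smooth positive function on $\mathbb R^2$, constant outside a compact set. The function $W=\kappa^{-1}\psi w$ satisfies
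$$\|W\|_{L^2_tH^k_x}\lesssim K^k\quad(k=0,1,2),\qquad\|DW\|\lesssim\Lambda_0.\tag{3.4}$$

Apply (Q2) and a finite angular partition. Up to errors $O(K^{-10})$, it suffices to estimate $\iint g_1g_2\overline W\,dx\,dt$, where
$$g_j=\chi_0(K_jt)\,p_j(-i\nabla/K_j)(\psi u_j).$$
Here $\chi_0\in C_c^\infty(\mathbb R)$ equals $1$ on $[-1,1]$. The symbol $p_j\in C_c^\infty(\mathbb R^2\setminus\{0\})$ is supported within angle $\pi/100$ of a direction $\nu_j$. By (Q3), $\|g_j\|_{L^4_{t,x}}\lesssim1$.

Let $\mathcal W$ be any fixed product, possibly empty, of the operators $K_j^{-1}D$, $K_j^{-1}\partial_1$, $K_j^{-1}\partial_2$. Then
$$\|\mathcal Wg_j\|\lesssim K_j^{-1/2}.\tag{3.5}$$
Indeed, $Du_j=0$, and commutation with $\Delta$ raises the order of an operator by at most one. By induction, $\mathcal Wg_j$ is a finite sum of terms $\tilde\chi(K_jt)K_j^{-n}\mathcal A\mathcal Pu_j$. Here $\mathcal A$ is a pseudodifferential operator with symbol bounds uniform in $K_j$, $\mathcal P$ is a differential operator supported in the chart, and their orders sum to $n$. Each such term satisfies (3.5).

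**Step 2: localization.** Choose a real Schwartz function $\phi$ with $\hat\phi$ supported in the unit ball and $\int\phi^3=1$. Set
$$\phi_y(x)=\phi\Big(\frac{x-y}\ell\Big),\qquad\varpi_y(x)=\Big(1+\frac{|x-y|}\ell\Big)^{-10},\qquad d\mu(y)=\ell^{-2}dy.$$
Then
$$\iint g_1g_2\overline W=\int\Big(\iint(\phi_yg_1)(\phi_yg_2)\overline{\phi_yW}\Big)d\mu(y).$$
Since $\ell^{-1}\le K^{-1/4}K_j$, the function $\phi_yg_j$ has Fourier support in
$$\Sigma_j=\{|\xi|\sim K_j,\ \angle(\xi,\nu_j)\le\pi/50\}.$$

Let $D_y$, $Q_\Lambda^y$ and $[\,\cdot\,]_{\lambda,y}$ be the objects of Lemma 3 for the constant $\kappa(y)$. For any function $\varphi(x)$,
$$D_y(\varphi g)=\varphi Dg+(\kappa(y)-\kappa)\varphi\Delta_0g+2\kappa(y)\nabla\varphi\cdot\nabla g+\kappa(y)(\Delta_0\varphi)g.\tag{3.6}$$
By (3.4), (3.6) and $\ell K^2=K/\ell\le\Lambda_0$,
$$\int\big(\|\phi_yW\|^2+\Lambda_0^{-2}\|D_y(\phi_yW)\|^2\big)\,d\mu\lesssim1.$$

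It is therefore enough to prove
$$\int\|Q^y_\Lambda(\phi_yg_1\cdot\phi_yg_2)\|^2\,d\mu\lesssim\frac\Lambda{KB}\qquad\text{for all }\Lambda\ge\lambda_1.\tag{3.7}$$
To see this, split $\phi_yW$ into the pieces $|D_y|\le\Lambda_0$ and $2^{k-1}\Lambda_0<|D_y|\le2^k\Lambda_0$ for $k\ge1$. By Cauchy–Schwarz, the $k$-th piece contributes $O\big(2^{-k}(2^k\Lambda_0/KB)^{1/2}\big)$. These bounds sum to the required one.

**Step 3: the frozen norms.** Call $\varphi$ a *bump at $y$* if, for all $\alpha$ and $n$,
$$|\partial^\alpha\varphi(x)|\lesssim_{\alpha,n}\ell^{-|\alpha|}(1+|x-y|/\ell)^{-n}.$$
Write $g^{(\alpha)}=K_j^{-|\alpha|}\partial_x^\alpha g$. Since $\ell^{-1}\le K_j\le\ell^{-2}$, identity (3.6) for a bump $\varphi$ takes the form
$$\lambda_j^{-1}D_y(\varphi g)=\ell\,\varphi\,K_j^{-1}Dg+\sum_{|\alpha|\le2}\varphi_\alpha\,g^{(\alpha)},$$
where the $\varphi_\alpha$ are again bumps at $y$.

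Iterating this three times and using (3.5), we obtain $[\phi_yg_j]^2_{\lambda_j,y}\lesssim a_j(y)+b_j(y)$, where
$$a_j(y)=\lambda_j\sum_{|\alpha|\le6}\|\varpi_yg_j^{(\alpha)}\|^2,\qquad b_j(y)=\lambda_j\ell^2\|\varpi_yr_j\|^2.$$
Here $r_j$ is a finite sum of functions $|\mathcal Wg_j|$, independent of $y$. Thus
$$\sup a_j+\int a_j\,d\mu\lesssim\ell^{-1},\qquad\sup b_j+\int b_j\,d\mu\lesssim\ell.$$
Consequently,
$$\int[\phi_yg_1]^2_{\lambda_1,y}[\phi_yg_2]^2_{\lambda_2,y}\,d\mu\lesssim1+\int a_1a_2\,d\mu\lesssim\ell^{-2}.\tag{3.8}$$

**Step 4: nearly parallel directions.** Suppose $\angle(\nu_1,\nu_2)\notin[\pi/4,3\pi/4]$. Then $\kappa(y)|\xi\cdot\zeta|\ge\epsilon_0KB$ on $\Sigma_1\times\Sigma_2$, for a fixed $\epsilon_0>0$.

If $\Lambda\ge\epsilon_0KB$, then (3.7) follows from $\|g_1g_2\|\lesssim1$. Otherwise, (3.2) and (3.8) bound the left side of (3.7) by $C(\lambda_1/KB)^5\ell^{-2}$. Since $\lambda_1/(KB)\le K^{-1/4}$, this is $O(\lambda_1/KB)$, as required.

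**Step 5: transverse directions.** Suppose $\angle(\nu_1,\nu_2)\in[\pi/4,3\pi/4]$. By (3.1) and the first inequality in (3.8), it suffices to prove $\int a_1a_2\,d\mu\lesssim1$.

Let $\tilde g_j$ be any of the functions $g_j^{(\alpha)}$ with $|\alpha|\le6$, and consider its averaged current
$$U_j(y)=\iint\phi_y^2\operatorname{Im}(\overline{\tilde g_j}\,\nabla\tilde g_j)\,dx\,dt=(2\pi)^{-2}\iint\xi\,|\widehat{\phi_y\tilde g_j}(t,\xi)|^2\,d\xi\,dt.$$
The second formula shows that $U_j(y)$ lies within angle $\pi/50$ of $\nu_j$, and that $|U_j(y)|\sim K_j\|\phi_y\tilde g_j\|^2$. Since $\int\partial_t|\tilde g_j|^2dt=0$, the first formula gives
$$\operatorname{div}U_j(y)=\iint\phi_y^2\,\kappa^{-1}\operatorname{Im}(\overline{\tilde g_j}\,D\tilde g_j)\,dx\,dt.$$
Hence, by (3.5),
$$\|\operatorname{div}U_j\|_{L^1(dy)}\lesssim\ell^2\|\tilde g_j\|\|D\tilde g_j\|\lesssim\ell^2.$$

Take the bisector of $\nu_1,\nu_2$ as the first coordinate axis. Both fields then have nonnegative first component. For any $z\in\mathbb R^2$, the determinant $\det(U_1(y),U_2(y+z))$ has constant sign and size comparable to $|U_1(y)||U_2(y+z)|$. Lemma 4 yields, uniformly in $z$,
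$$\int\|\phi_y\tilde g_1\|^2\|\phi_{y+z}\tilde g_2\|^2\,d\mu(y)\lesssim\frac{\ell^2}{K_1K_2}=\frac1{\lambda_1\lambda_2}.$$
Finally, $\varpi_y(x)^2\lesssim\int\varpi_0(z)^2\phi_{y+z}(x)^2\,d\mu(z)$. Applying this to both factors gives $\int a_1a_2\,d\mu\lesssim1$. ∎

## 4. Quadrilinear estimates

For an interval $I$, define
$$\|f\|_{X(I)}=\|f\|_{L^\infty(I;L^2)}+|I|^{1/2}\|Df\|_{L^2(I\times M)}.$$
A smooth function $\chi(t)$ is *adapted to $I$* if $0\le\chi\le\mathbf 1_I$ and $|\chi'|\lesssim|I|^{-1}$.

**Proposition 5.** *Let $A\le A'$ and $B\le B'$. Put $K=\max(A',B')$, and let $|I|=\delta\le1/K$. Let $f_1,f_2,f_3,f_4$ take values in the ranges of $P_A,P_{A'},P_B,P_{B'}$ respectively, with $\|f_j\|_{X(I)}\le1$. For $0\le\chi\le\mathbf 1_I$, put*
$$q=\Big|\iint\chi(t)\,f_1f_2\overline{f_3f_4}\Big|.$$

*(a) We have $q\lesssim\beta(A,B)\beta(A',B')$ and $q\lesssim\big(AB/(A'B')\big)^{1/2}$.*

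*Suppose in addition that $\chi$ is adapted to $I$ and $\delta\ge K^{-2}$.*

*(b) If $A'\wedge B'\le K/8$, then $q\lesssim\beta(A,B)\,(A'\wedge B')\,K^{-2}\delta^{-1/2}$.*

*(c) If $A'\wedge B'\ge K/4$, then $q\lesssim\beta(A,B)\,K^{-1/2}\big((A\wedge B)^{1/2}+\delta^{-1/4}\big)$.*

*Proof.* Extend $f_j$ beyond $I$ as a free solution, and cut it off smoothly inside the concentric interval of length $3\delta$. Then $\delta^{-1/2}\|f_j\|+\delta^{1/2}\|Df_j\|\lesssim1$. Hence
$$f_j=\int e^{it\sigma}e^{it\Delta}f_j^\sigma\,d\sigma,\qquad\int\|f_j^\sigma\|_2\,d\sigma\lesssim1,\qquad\int_{|\sigma|>R}\|f_j^\sigma\|_2\,d\sigma\lesssim(\delta R)^{-1/2}.\tag{4.1}$$
In particular, (Q3) holds for products of two of the $f_j$.

(a) Apply Cauchy–Schwarz with the pairings $(f_1f_3)(f_2f_4)$ and $(f_1f_4)(f_2f_3)$. For the second, note that $\beta(A,B')\le(A/B')^{1/2}$ and $\beta(B,A')\le(B/A')^{1/2}$.

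(b) Absorb $\chi$ into $f_1$, which preserves the bounds above. Choose a kernel $k$ with $\|k\|_{L^1}\lesssim1$, such that $\hat k=1$ on $|\sigma|\le K^2/16$ and $\hat k=0$ on $|\sigma|\ge K^2/8$. Put
$$f_j^{\rm lo}(t)=\int k(r)e^{ir\Delta}f_j(t-r)\,dr,\qquad f_j^{\rm hi}=f_j-f_j^{\rm lo}.$$
Then $\|f_j^{\rm hi}\|\lesssim K^{-2}\delta^{-1/2}$.

Each function $e^{ir\Delta}f_j(\cdot-r)$ satisfies (4.1) and is supported in an interval of length $3\delta$. So the $L^\infty_tL^2_x$ bound and the bilinear bound hold on all of $\mathbb R\times M$, for the $f_j^{\rm lo}$ as well as for the $f_j$.

The integral of $f_1^{\rm lo}f_2^{\rm lo}\overline{f_3^{\rm lo}f_4^{\rm lo}}$ vanishes. Indeed, the eigenvalues in one of the pairs $(f_1,f_2)$, $(f_3,f_4)$ sum to at least $K^2$. Those in the other pair sum to at most $K^2/8$. The four modulations $\sigma_j$ total at most $K^2/2$, so the time frequency of the product is never zero.

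By telescoping, four terms remain. Each has one factor $f_j^{\rm hi}$, and its other factors are of the form $f_i$ or $f_i^{\rm lo}$. Use the pairing $(f_1f_3)(f_2f_4)$. Estimate the pair containing $f_j^{\rm hi}$ by Bernstein's inequality on its lower frequency, and the other pair by (Q3). This gives
$$q\lesssim K^{-2}\delta^{-1/2}\big[(A\wedge B)\beta(A',B')+(A'\wedge B')\beta(A,B)\big].$$
The first term in brackets is at most the second, since $AB\le A'B'$.

(c) After complex conjugation we may assume $A\le B$. Put $\rho=\max(A,\delta^{-1/2})$, so that $K^{1/2}\le\rho\le K$. We must show
$$q\lesssim(A/B)^{1/2}(\rho/K)^{1/2}.$$
If $B^2\le K\rho$, this follows from the second bound in (a). So assume $B^2>K\rho$, which implies $B\ge K^{3/4}$.

Set $\Lambda_0=K\rho$ and insert (4.1). By (Q3), the region where some $|\sigma_j|>\Lambda_0$ contributes at most a constant times
$$(\delta\Lambda_0)^{-1/2}\frac{(AB)^{1/2}}K\le(\rho/K)^{1/2}(A/B)^{1/2}.$$

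In the remaining region we must bound $\iint v_3v_4\bar w$. Here the $v_j$ are normalized free waves at the given frequencies, and $w=\chi e^{it\sigma}v_1v_2$ with $|\sigma|\le4\Lambda_0$. We have $D(v_1v_2)=2\nabla v_1\cdot\nabla v_2$. Since $\delta^{-1}\le\Lambda_0$ and $AK\le\Lambda_0$, (Q3) gives
$$\|w\|+K^{-2}\|w\|_{L^2_tH^2_x}+\Lambda_0^{-1}\|Dw\|\lesssim(A/K)^{1/2}.$$
Translate in time and apply Proposition 2 at the frequencies $B'\sim K$ and $B$. It gives the bound $(\rho/B)^{1/2}(A/K)^{1/2}$, as required. ∎

### The decomposition used below

Let $u,v$ be solutions, $w=v-u$, and $f,g\in\{u,v\}$. Put
$$\Theta_K(t)=\int_Mf_{\le K}\,g_{\le K}\,\overline{w_{\le K}}^{\,2}.$$
Then $\Theta_K-\Theta_{K/2}$ is a sum of terms as in Proposition 5. The frequencies of $f,g$ are ordered as $A\le A'$, those of the two copies of $w$ as $B\le B'$, and $\max(A',B')=K$. For a given interval $I$ we write
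$$z_L=\|u_L\|_{X(I)}+\|v_L\|_{X(I)},\qquad d_L=\|w_L\|_{X(I)}\le z_L.$$

Given $\delta>0$, a smooth partition of unity gives
$$\mathbf 1_{[t_0,t_1]}=\sum_I\chi_I+\chi_*.\tag{4.2}$$
The intervals $I\subset[t_0,t_1]$ have length $\delta$ and bounded overlap, and $\chi_I$ is adapted to $I$. The *boundary part* $\chi_*$ takes values in $[0,1]$ and is supported in two subintervals of $[t_0,t_1]$ of length at most $\delta$.

Finally,
$$Dw=(|u|^2+|v|^2)w+uv\bar w,\qquad\frac d{dt}\|w\|_2^2=2\operatorname{Im}\int_Muv\,\bar w^2.\tag{4.3}$$
For solutions in $L^\infty_tH^{1/2}$, the second identity holds in integrated form. To see this, differentiate $\|w_{\le K}\|_2^2$ and let $K\to\infty$, using $H^{1/2}\subset L^4$ and dominated convergence. In the same way, $\int\Theta_K\,dt\to\iint fg\bar w^2$.

## 5. Uniqueness: proof of Theorem 1(2)

Constants in this section may depend on $R$. Assume $|J|\le1$ and put $\Omega=\sup_J\|w\|_2$. It suffices to prove $\Omega^2\le2\|w(t_0)\|_2^2$ when $|J|$ is small in terms of $R$, and then to iterate.

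**Short-time norms.** We have $\|F(u)\|_{4/3}+\|F(v)\|_{4/3}\lesssim1$ and $\|Dw\|_1\lesssim\Omega$. Bernstein's inequality gives
$$z_L\lesssim L^{-1/2},\qquad d_L\lesssim\Omega\qquad(I\subset J,\ |I|\le1/L).\tag{5.1}$$

Summing the $L^4$ estimate over $O(L)$ intervals gives $\|u_L\|_{L^4(J\times M)}\lesssim L^{-1/4}$. Interpolating with $\|u_L\|_\infty\lesssim L^{1/2}$ gives $\|u_L\|_{L^5(J\times M)}\lesssim L^{-1/10}$. So $u$, and likewise $v$, is bounded in $L^5(J\times M)$.

It follows that $\|Dw\|_{L^2(J;L^{10/9})}\lesssim\Omega$, and hence $\|Dw_B\|_{L^2(J\times M)}\lesssim B^{4/5}\Omega$. On an interval $I$ of length $1/K$ we have
$$d_B^2\lesssim K\|w_B\|_{L^2(I\times M)}^2+K^{-1}\|Dw_B\|^2_{L^2(I\times M)}.$$
Therefore, for the intervals in (4.2) with $\delta=1/K$ and for $B\le K$,
$$K^{-1}\sum_Id_B^2\lesssim\|w_B\|^2_{L^2(J\times M)}+K^{-2/5}\Omega^2.\tag{5.2}$$

**A simplified quadrilinear bound.** For $\delta=1/K$ and adapted $\chi$, Proposition 5 implies
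$$q\lesssim(AA')^{1/2}K^{-9/8}+\mathbf 1_{\{A'\wedge B'\ge K/4\}}\Big(\frac{A\wedge B}K\Big)^{3/4}.\tag{5.3}$$
In case (b), take the geometric mean of (b) and the second bound in (a), with weights $2/3$ and $1/3$. This gives $q\lesssim A^{1/2}B^{-1/6}(A'\wedge B')^{1/2}K^{-7/6}$. In case (c), equal weights give
$$q\lesssim\big((A\wedge B)/K\big)^{3/4}+(A\wedge B)^{1/2}K^{-5/8},$$
and here $A'\sim K$. This proves (5.3).

**Summation.** Fix a dyadic $K_0$ and take $f=u$, $g=v$. Since $\|u_{\le K_0}\|_\infty+\|v_{\le K_0}\|_\infty\lesssim K_0^{1/2}$, we have $|\Theta_{K_0}|\lesssim K_0\Omega^2$. For $K>K_0$, integrate $\Theta_K-\Theta_{K/2}$ over a subinterval of $J$, using (4.2) with $\delta=1/K$.

For the boundary part, use the first bound in (a), (5.1), and $\beta(A',B')A'^{-1/2}\le K^{-1/2}$. Its contribution is $O(K^{-1/2}\log^3(2K)\,\Omega^2)$.

The first term in (5.3), summed over $O(K)$ intervals, contributes $O(K^{-1/8}\log^3(2K)\,\Omega^2)$.

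For the second term, use $\sum_A(A\wedge B)^{3/4}A^{-1/2}\lesssim B^{1/4}$. Its contribution is at most a constant times
$$K^{-1}\sum_I\sum_{B\le K}\ \sum_{K/4\le B'\le K}(B/K)^{1/4}d_Bd_{B'}\lesssim\sum_{B\le K}(B/K)^{1/4}K^{-1}\sum_Id_B^2.$$
By (5.2), the sum of this over $K>K_0$ is $O\big((|J|+K_0^{-2/5})\Omega^2\big)$.

Now (4.3) gives
$$\Omega^2\le\|w(t_0)\|_2^2+C\big(|J|K_0+K_0^{-1/10}\big)\Omega^2.$$
Choose $K_0$ large and then $|J|$ small. ∎

## 6. Almost conservation

Define
$$e_K(f)^2=K^{-1}\Big(1+\sum_L(L\wedge K)^2\|f_L\|_2^2\Big),\qquad\|f\|_{Z_N}=N^{-1/2}\|f_{\le N}\|_{\mathcal B}+\|f_{>N}\|_{H^{1/2}}.$$
Summing a geometric series shows that $\|f\|_{Z_K}\lesssim\|f\|_{Z_N}$ for $K\ge N$.

Throughout this section, $u$ is a smooth solution with $\|u_0\|_2\le m$, and constants depend only on $M$ and $m$. We assume
$$T\ge1,\qquad N\ge2,\qquad N^{-1/2}\le\eta\le1,\qquad\sup_{[0,T]}\|u(t)\|_{Z_N}\le\eta.\tag{6.1}$$
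Put $c_K=\sup_{[0,T]}e_K(u(t))$.

**Proposition 6.** *Under (6.1),*
$$c_N\lesssim e_N(u_0)+(\eta+T\eta^{3/2})\sum_{K\ge N}(N/K)^{1/8}c_K.$$

Let $\omega=c_NN^{-1/2}$, so that $N\omega\ge1$. For $K\ge N$ we have $c_K\lesssim\eta$ and, at every time in $[0,T]$,
$$\|u_{\le K}\|_{\mathcal B}\lesssim\eta K^{1/2},\quad\|u_{\le K}\|_{H^1}\lesssim c_KK^{1/2},\quad\|u_{\ge K}\|_2\le c_KK^{-1/2},\quad\|u_{>K}\|_4\lesssim\eta.\tag{6.2}$$
Fix $0\le h\le N^{-2}$. On $[0,T-h]$, let $v=u(\cdot+h)$ and $w=v-u$.

### 6.1. Short-time norms

**Lemma 7.** *We have $\|w(t)\|_2\lesssim\omega$. If $I\subset[0,T-h]$ and $|I|\le1/N$, then*

1. *$\sum_{L\le N}Lz_L\lesssim\eta N^{1/2}$, and $z_L\lesssim1$ for $L\le N$;*
2. *$z_L\lesssim c_LL^{-1/2}$ for $N\le L\le1/|I|$;*
3. *$d_L\lesssim\omega\min(1,L/N)$ for $L\le1/|I|$.*

*Proof.* For (1) and (2) it suffices to treat $u$, since $v$ is a translate of $u$. Let $K\ge N$. Pointwise,
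$$|F(u)-F(u_{\le K})|\lesssim|u_{\le K}|^2|u_{>K}|+|u_{>K}|^3.$$
By (6.2), the first term is $O(c_KK^{1/2})$ in $L^2$, and the second is $O(c_KK^{-1/2})$ in $L^1$. Hence
$$\|P_{\le K}(F(u)-F(u_{\le K}))\|_2\lesssim c_KK^{1/2}.\tag{6.3}$$
Also $\|F(u_{\le K})\|_{H^1}\lesssim c_KK^{3/2}$. Thus $\|P_KF(u)\|_2\lesssim c_KK^{1/2}$, which proves (2).

By (2.2) and (6.3), $\|P_{\le N}F(u)\|_{\mathcal B}\lesssim\eta N^{3/2}$. Duhamel's formula on $I$ then gives
$$\sum_{L\le N}L\sup_I\|u_L\|_2\lesssim\eta N^{1/2}.$$
Now apply (2.1) with these suprema, and (6.3) again. We obtain
$$\sum_{L\le N}L\sup_I\|P_LF(u)\|_2\lesssim\eta N^{3/2}.$$
This proves the first part of (1). The second part follows from (6.3) and $\|F(u_{\le N})\|_2\lesssim N$.

For (3), first note that
$$\|F(u)\|_1\lesssim\|u_{\le N}\|_2^2\|u_{\le N}\|_{H^1}+\|u_{>N}\|_4^2\|u_{>N}\|_2\lesssim N\omega.$$
So $\|\partial_tu_L\|_2\lesssim LN\omega$ for $L\le N$. Since $h\le N^{-2}$ and $\|w_{>N}\|_2\le2\omega$, we get
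$$\|w_L\|_2\lesssim\omega\min(1,L/N),\qquad\|w\|_2\lesssim\omega.\tag{6.4}$$

It remains to show that $\|P_LDw\|_2\lesssim L\omega$, because $|I|L\le\min(1,L/N)$. By (4.3), $Dw$ is a sum of products $fgw$, up to conjugates, with $f,g\in\{u,v\}$. By (6.2),
$$\|fg-f_{\le N}g_{\le N}\|_2\lesssim1.$$
This part of the product is therefore $O(\omega)$ in $L^1$, and Bernstein's inequality applies. For the other part, let $\varphi=P_L\varphi$. By (6.4) and (2.2),
$$\Big|\int f_{\le N}g_{\le N}w\varphi\Big|\lesssim\frac\omega N\|f_{\le N}g_{\le N}\varphi\|_{\mathcal B}\lesssim L\omega\|\varphi\|_2.\qquad∎$$

### 6.2. The increment

**Lemma 8.** *For $f,g\in\{u,v\}$ and $0\le t_1\le T-h$,*
$$\Big|\int_0^{t_1}\!\!\int_Mfg\,\bar w^2\Big|\lesssim\mathcal E:=T\eta^{3/2}\,\frac{c_N}N\sum_{K\ge N}(N/K)^{1/8}c_K.$$

*Proof.* Note that $\mathcal E\ge T\eta^{3/2}\omega^2$. Let $K_0$ be the largest dyadic number not exceeding $N^{1/2}$. By (6.2) and (6.4),
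$$|\Theta_{K_0}|\lesssim\eta^2N\cdot\omega^2/N=\eta^2\omega^2,$$
which contributes $O(\mathcal E)$. For $K>K_0$, integrate $\Theta_K-\Theta_{K/2}$ using (4.2) with $\delta=1/\max(K,N)$. Then $K^{-2}\le\delta\le K^{-1}$. We use the same partition for all $K\le N$.

**Boundary parts.** For $K\le N$, the boundary terms telescope. Their sum is at most a constant times
$$N^{-1}\sup(|\Theta_N|+|\Theta_{K_0}|)\lesssim\eta^2\omega^2.$$

For $K>N$, write $\Theta_K-\Theta_{K/2}$ as four terms. Each has one factor at frequency $K$, and three factors truncated at $K$ or $K/2$. Put the first factor, and a different factor of type $w$, in $L^2$. Put the other two in $L^\infty$. The boundary term is then at most a constant times
$$K^{-1}\cdot c_KK^{-1/2}\cdot\omega\cdot\eta^2K=\eta^2\frac{c_Nc_K}N(N/K)^{1/2}.$$
These bounds sum to $O(\mathcal E)$.

**Adapted parts.** For given $K$ and $I$, define
$$S=\sum_{B\le K}B^{-1/2}d_B\sum_{A\le K}\big(\delta^{-1/4}A^{1/2}+A\wedge B\big)z_A,\qquad R=\sum_{\max(A',B')=K}\frac{A'\wedge B'}K\,z_{A'}d_{B'}.$$
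Let $R_0\le R$ be the part of $R$ where $A'\wedge B'\ge K/4$. We have
$$\beta(A,B)\le(A/B)^{1/2},\qquad\beta(A,B)(A\wedge B)^{1/2}\le(A\wedge B)B^{-1/2}.$$
So Proposition 5(b),(c) gives
$$\Big|\int\chi_I(\Theta_K-\Theta_{K/2})\,dt\Big|\lesssim S\big(K^{-1}\delta^{-1/4}R+K^{-1/2}R_0\big).\tag{6.5}$$
By Lemma 7(1),
$$\sum_{A\le N}A^{1/2}z_A\lesssim\sum_AA^{1/2}\min(1,\eta N^{1/2}/A)\lesssim\eta^{1/2}N^{1/4}.\tag{6.6}$$

*The range $K_0<K\le N$.* Here $\delta=1/N$. Lemma 7 and (6.6) give
$$S\lesssim\eta^{1/2}\omega(K/N)^{1/2},\qquad R\lesssim\eta\omega N^{-1/2},\qquad R_0\lesssim\frac\omega N\sum_{K/4\le A'\le K}A'z_{A'}.$$
Thus (6.5) is at most a constant times
$$\frac{\eta^{3/2}\omega^2}N\Big(\frac{N^{1/2}}K\Big)^{1/2}+\frac{\eta^{1/2}\omega^2}{N^{3/2}}\sum_{K/4\le A'\le K}A'z_{A'}.$$
For fixed $I$, the sum over $K$ is $O(\eta^{3/2}\omega^2/N)$, by Lemma 7(1). There are $O(TN)$ intervals, so the total is $O(\mathcal E)$.

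*The range $K>N$.* Here $\delta=1/K$. Lemma 7 and (6.6) give
$$\sum_{A\le K}A^{1/2}z_A\lesssim\eta^{1/2}N^{1/4}+\eta\log(2K/N),\qquad\sum_{A\le K}(A\wedge B)z_A\lesssim\eta\max(B,N)^{1/2}.$$
Also $\sum_{B\le K}B^{-1/2}d_B\lesssim\omega N^{-1/2}$. Together with Lemma 7(3), these bounds give
$$S\lesssim\eta^{1/2}\omega(K/N)^{1/4}\log(2K/N)\lesssim\eta^{1/2}\omega(K/N)^{3/8}.$$
Since $d_L\le z_L$,
$$R\lesssim K^{-1}z_K\sum_{L\le K}Lz_L\lesssim\eta c_K/K.$$
So (6.5) is $O\big(\eta^{3/2}\omega c_KK^{-3/2}(K/N)^{3/8}\big)$. Summing over $O(TK)$ intervals gives a constant times
$$T\eta^{3/2}\frac{c_Nc_K}N(N/K)^{1/8}.$$
The sum over $K$ is at most $\mathcal E$. ∎

### 6.3. Proof of Proposition 6

**The derivative of $G_h$.** The equation gives
$$\frac d{dt}\langle v,u\rangle=-i\int(|v|^2-|u|^2)v\bar u.$$
We also have the pointwise identities
$$2\operatorname{Re}(v\bar u)=|u|^2+|v|^2-|w|^2,\qquad(|v|^2-|u|^2)|w|^2=\operatorname{Re}\big((v^2-u^2)\bar w^2\big).$$
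Together with (4.3), they show that the functional (1.3) satisfies
$$G_h'(t)=\operatorname{Im}\int uv\,\bar w^2-\tfrac12\operatorname{Re}\int(v^2-u^2)\,\bar w^2.$$
By Lemma 8,
$$|G_h(t)-G_h(0)|\lesssim\mathcal E\qquad(0\le h\le N^{-2},\ 0\le t\le T-h).\tag{6.7}$$

**The average of $G_h$.** Let $h_0=N^{-2}$ and $0\le t\le T-h_0$. Put
$$\overline G(t)=h_0^{-1}\int_0^{h_0}G_h(t)\,dh,\qquad\mathcal V(t)=\int_0^{h_0}(1-r/h_0)\|u(t+r)\|_4^4\,dr.$$
Also put
$$a(x)=1-\frac{\sin x}x+\frac{1-\cos x}x,\qquad a(0)=0.$$
Then $a(x)\sim\min(x,1)$ for $x\ge0$. We claim that
$$\overline G(t)=\langle a(-h_0\Delta)u(t),u(t)\rangle+\tfrac12\mathcal V(t)+O(\eta\omega^2).\tag{6.8}$$

By conservation of mass, $\frac12\|w\|_2^2=\|u\|_2^2-\operatorname{Re}\langle v,u\rangle$. Insert Duhamel's formula for $v(t)=u(t+h)$ and average in $h$. The result is
$$\overline G(t)=\langle a(-h_0\Delta)u(t),u(t)\rangle+\operatorname{Re}Y-\operatorname{Im}Y-\tfrac12\mathcal V(t),$$
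where
$$Y=\int_0^{h_0}\Big\langle F(u(t+r)),\ h_0^{-1}\int_0^{h_0-r}e^{-i\rho\Delta}u(t)\,d\rho\Big\rangle dr.$$
We can write
$$Y=\mathcal V(t)+\int_0^{h_0}\langle F(u(t+r)),\Psi_r\rangle\,dr,\qquad\Psi_r=h_0^{-1}\int_0^{h_0-r}\big(e^{-i\rho\Delta}u(t)-u(t+r)\big)\,d\rho.$$

The spectral theorem gives $\|(e^{-i\rho\Delta}-1)u(t)\|_2\lesssim\omega$ for $0\le\rho\le h_0$. With (6.4), this gives $\|\Psi_r\|_2\lesssim\omega$. Moreover,
$$\|\Psi_r\|_4\lesssim\sup_{[0,T]}\|u\|_{H^{1/2}}\lesssim N\omega,\qquad\|u_{\le N}\|_6^3\lesssim\|u_{\le N}\|_{H^1}^2\lesssim(N\omega)^2.$$
Using $|F(u)|\lesssim|u_{\le N}|^3+|u_{>N}|^3$, we find
$$|\langle F(u(t+r)),\Psi_r\rangle|\lesssim(N\omega)^2\omega+\eta^3N\omega\lesssim\eta(N\omega)^2.$$
Integrating in $r$ proves (6.8).

**Upper bound at time zero.** For $0\le r\le h_0$, (6.4) gives $\|P_{\le N}(u(r)-u_0)\|_4\lesssim N^{1/2}\omega\lesssim1$. Therefore
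$$\|u(r)\|_4^4\lesssim1+\|P_{\le N}u_0\|_4^4\lesssim Ne_N(u_0)^2.$$
By (6.8),
$$\overline G(0)\le C\big(N^{-1}e_N(u_0)^2+\eta\omega^2\big).$$

**Lower bound at time $t$.** The defocusing sign enters here: $\mathcal V\ge0$ appears in (6.8) with a plus sign. Hence, for $t\le T-h_0$,
$$N^{-1}e_N(u(t))^2\le C\,\overline G(t)+C'(N^{-2}+\eta\omega^2).$$
For $T-h_0<t\le T$ we have $t\ge h_0$. Apply the same calculation to the reversed solution $\bar u(T-\cdot)$, which also satisfies (6.1), at time $T-t$. It gives the same lower bound with $\overline G(t)$ replaced by $h_0^{-1}\int_0^{h_0}G_h(t-h)\,dh$.

By (6.7), both averages equal $\overline G(0)+O(\mathcal E)$. Since $e_N(u_0)^2\ge1/N$, we conclude that
$$c_N^2\lesssim e_N(u_0)^2+\eta c_N^2+N\mathcal E.$$
Divide by $c_N\ge e_N(u_0)$. ∎

## 7. Global solutions

Define
$$\gamma_K(f)=\sum_{L\ge K}(K/L)^{1/16}e_L(f),\qquad\Gamma_N(f)=(\log_22N)^{1/2}\gamma_N(f)+\Big(\sum_{K>N}\gamma_K(f)^2\Big)^{1/2}.$$

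**Proposition 9.** *There are $\epsilon_1,C>0$, depending only on $M$ and $m$, with the following property. Let $u_0$ be smooth with $\|u_0\|_2\le m$, and let $T\ge1$ and $N\ge2$. If $T\,\Gamma_N(u_0)^{3/2}\le\epsilon_1$, then*
$$\sup_{|t|\le T}e_K(u(t))\le C\gamma_K(u_0)\qquad\text{for all }K\ge N.\tag{7.1}$$

*Proof.* By time reversal it suffices to treat $[0,T]$.

First assume (6.1), with $T\eta^{3/2}$ small. Then $\eta$ is small too. For every $K\ge N$, hypothesis (6.1) holds with $(K,C\eta)$ in place of $(N,\eta)$. So Proposition 6 applies at every scale $K\ge N$.

Put $\tilde c_K=\sum_{L\ge K}(K/L)^{1/16}c_L$, which is finite because $c_L\lesssim\eta$. Summing the inequalities of Proposition 6 with these weights gives
$$\tilde c_K\lesssim\gamma_K(u_0)+(\eta+T\eta^{3/2})\tilde c_K.$$
The last term can be absorbed, and (7.1) follows. By Cauchy–Schwarz over the $\log_22N$ frequencies $L\le N$, (7.1) implies
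$$\sup_{[0,T]}\|u(t)\|_{Z_N}\le C_1\Gamma_N(u_0),\tag{7.2}$$
where $C_1=C_1(M,m)\ge1$.

It remains to verify (6.1). Set $\eta=2C_1\Gamma_N(u_0)$. Then $\eta\ge N^{-1/2}$, and $T\eta^{3/2}$ is small if $\epsilon_1$ is small. For $0\le\alpha\le1$, let $u^\alpha$ be the global smooth solution with data $\alpha u_0$, and put
$$n(\alpha)=\sup_{[0,T]}\|u^\alpha(t)\|_{Z_N}.$$
The solutions $u^\alpha$ are uniformly bounded in $H^1$ by (Q1). By Theorem 1(2) and interpolation, $n$ is continuous. We have $n(0)=0$ and $\Gamma_N(\alpha u_0)\le\Gamma_N(u_0)$. By (7.2), $n(\alpha)\le\eta$ implies $n(\alpha)\le\eta/2$. Hence $n(1)\le\eta/2$. ∎

### Proof of Theorem 1(1)

Let $1/2\le s<1$. We have $\sum_KK^{2s-2}(L\wedge K)^2\sim L^{2s}$. So the map
$$f\longmapsto\big(K^{s-1/2}e_K(f)\big)_K$$
is Lipschitz from $H^s$ to $\ell^2$. By Young's inequality, so is the map $f\mapsto\big(K^{s-1/2}\gamma_K(f)\big)_K$.

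In particular, $\sum_K\gamma_K(u_0)^2<\infty$ for $u_0\in H^{1/2}$. The sum of $1/\log_22N$ over dyadic $N$ diverges. It follows that
$$\liminf_{N\to\infty}\Gamma_N(u_0)=0.$$
Given $u_0\in H^s$ and $T\ge1$, take $m=\|u_0\|_2+1$ and choose $N\ge2$ with $T\Gamma_N(u_0)^{3/2}<\epsilon_1$.

Let $u^n$ be the smooth solution with data $P_{\le2^n}u_0$. This projection does not increase any $\gamma_K$, so Proposition 9 applies to every $u^n$. For $L\ge N$ it gives
$$\sup_{|t|\le T}\|u^n_{>L}(t)\|_{H^s}^2\lesssim\sum_{K>L}K^{2s-1}\gamma_K(u_0)^2.\tag{7.3}$$
With conservation of mass, this shows that the $u^n$ are bounded in $C([-T,T];H^s)$ and have uniformly small high-frequency tails. By Theorem 1(2), they are Cauchy in $C([-T,T];L^2)$, and therefore in $C([-T,T];H^s)$.

The limit $u$ solves (1.1), conserves mass, and satisfies (7.1) and (7.3). Since $T$ is arbitrary, uniqueness gives a global solution.

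Now let $u_{0,j}\to u_0$ in $H^s$. Then $\big(K^{s-1/2}\gamma_K(u_{0,j})\big)_K$ converges in $\ell^2$. So the same $m$ and $N$ work for all large $j$, and the tails in (7.3) are small uniformly in $j$. Theorem 1(2) gives convergence of the solutions in $C([-T,T];L^2)$, and hence in $C([-T,T];H^s)$. ∎

### Proof of Theorem 1(3)

Let $s>1/2$. Constants may now depend on $s$, $\varepsilon$ and $\|u_0\|_{H^s}$. We have $\gamma_K(u_0)\lesssim K^{1/2-s}$, so
$$\Gamma_N(u_0)\lesssim N^{1/2-s}(\log2N)^{1/2}.$$
Thus the condition $T\Gamma_N(u_0)^{3/2}<\epsilon_1$ holds for some $N\lesssim T^{\frac4{6s-3}+\varepsilon}$.

For $|t|\le T$, (7.3) gives $\|u_{>N}(t)\|_{H^s}\lesssim1$. Conservation of mass and (7.1) give
$$\|u_{\le N}(t)\|_{H^s}\lesssim\|u_{\le N}(t)\|_{H^1}^s\lesssim\big(N^{1/2}\gamma_N(u_0)\big)^s\lesssim N^{s(1-s)}\lesssim T^{\frac{4s(1-s)}{6s-3}+\varepsilon}.\qquad∎$$

## References

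1. N. Burq, N. Camps, M. Latocca, C. Sun, N. Tzvetkov, *The second Picard iteration of NLS on the 2d sphere does not regularize Gaussian random initial data*, arXiv:2404.18241.
2. N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004), 569–605.
3. N. Burq, P. Gérard, N. Tzvetkov, *Bilinear eigenfunction estimates and the nonlinear Schrödinger equation on surfaces*, Invent. Math. 159 (2005), 187–223.
4. Q. Chen, Y. Song, J. Zheng, *Global well-posedness for rough solutions of defocusing cubic NLS on three dimensional compact manifolds*, arXiv:2407.03908.
5. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Almost conservation laws and global rough solutions to a nonlinear Schrödinger equation*, Math. Res. Lett. 9 (2002), 659–682.
6. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Resonant decompositions and the I-method for the cubic nonlinear Schrödinger equation on $\mathbb R^2$*, Discrete Contin. Dyn. Syst. 21 (2008), 665–686.
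7. J. Glimm, *Solutions in the large for nonlinear hyperbolic systems of equations*, Comm. Pure Appl. Math. 18 (1965), 697–715.
8. Z. Hani, *A bilinear oscillatory integral estimate and bilinear refinements to Strichartz estimates on closed manifolds*, Anal. PDE 5 (2012), 339–363; arXiv:1008.2827.
9. Z. Hani, *Global well-posedness of the cubic nonlinear Schrödinger equation on closed manifolds*, Comm. Partial Differential Equations 37 (2012), 1186–1236; arXiv:1008.2826.
10. S. Herr, B. Kwak, *Global well-posedness of the cubic nonlinear Schrödinger equation on $\mathbb T^2$*, Invent. Math.
11. A. Ionescu, C. Kenig, D. Tataru, *Global well-posedness of the KP-I initial-value problem in the energy space*, Invent. Math. 173 (2008), 265–304.
12. F. Planchon, N. Tzvetkov, N. Visciglia, *On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds*, Anal. PDE 10 (2017), 1123–1147.
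13. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009), 261–290.
14. T. Tao, *Global regularity of wave maps I. Small critical Sobolev norm in high dimension*, Int. Math. Res. Not. (2001), 299–328.
15. M. Zworski, *Semiclassical Analysis*, Graduate Studies in Mathematics 138, AMS, 2012.
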